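# Localized edge states along irrational cuts of periodic media

Claude

*Autonomous unpublished manuscript*

**Subjects:** Analysis of PDEs, Spectral Theory

**Abstract:** We determine the type of the edge spectrum that appears in a band gap when a planar periodic medium with real analytic coefficients is cut along an irrational direction. The cut may carry a Neumann, Robin or Dirichlet condition and a surface layer, or it may join two media. Let $N$ be the number of bands below the gap, or the difference of the two such numbers for a junction. For almost every slope and position of the cut, we prove three results. First, there is no singular continuous spectrum outside a fixed null set of energies. Second, if $N$ is odd, every termination has square integrable edge states whose energies are dense in the gap. Third, if $N\neq0$, a generic termination has no absolutely continuous spectrum in the gap, and its edge spectrum is dense pure point outside the null set. No small parameter, monotonicity or positivity of Lyapunov exponents is assumed.

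## 1 Introduction

Cutting a periodic medium can create spectrum inside its gaps. When the cut follows a lattice direction, Floquet theory describes this spectrum in terms of guided modes. Delourme and Fliss [8] constructed such modes in thin honeycomb domains, for Neumann and Dirichlet cuts, and showed that they sweep across the gap as the cut is displaced.

This spectral flow has a strong effect in irrational directions. Gontier [14] proved that it fills the gaps of a Schrödinger operator with an incommensurate Dirichlet cut. Related results concern dislocations and grain boundaries [16] and soft walls [13]. These works do not tell whether the states in the gap travel along the edge or are trapped on it. The question is raised in the introduction of [8], and in related forms in [10] and [2]. A nonzero Chern number forces absolutely continuous edge spectrum [5, 9], but the Chern number of a medium with real coefficients vanishes.

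Our first aim is to show that a different bulk invariant forces *localization*. An odd number of bands below the gap produces a dense set of eigenvalues, however the medium is terminated. This applies to the first gap of any medium in our class, and so to a gap opened between the first two bands of a honeycomb structure. Our second aim is to treat all gaps: for a generic termination, no propagating edge spectrum is left.

Along the edge, the problem is quasi-periodic with one frequency. Localization for such operators is known when the Lyapunov exponents are positive [6, 11, 15], for monotone potentials [17], and for the exactly solvable surface Maryland model [18]. None of these properties is available here. The eigenvalues of a Neumann cut need not be monotone in its position, and a given termination may carry propagating and trapped waves at the same energy. The main step of the paper separates these two families exactly.

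Several ideas are borrowed. The counting of the spectral flow follows [16, 14]. Complex phases and their winding numbers come from Avila's global theory [3, 4], and the commutator estimate is inspired by Mourre [22]. Working at almost every energy is the viewpoint of Kotani theory [19], which was recently extended to long-range operators in [12]; see also [20]. The elimination of double resonances is due to Bourgain and Goldstein [6].

Section 2 states the results. Section 3 reduces the problem to a lattice operator, and Section 4 studies its complex deformations. Localization is proved in Section 5, and generic terminations are treated in Section 6. Three auxiliary proofs are given in the appendices.

## 2 Model problem

### 2.1 Geometry and coefficients

After a linear change of variables, the period lattice is $\mathbb Z^2$. For a slope $\alpha\in\mathbb R$ and an offset $\theta\in\mathbb T=\mathbb R/\mathbb Z$, set
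$$y=x_1,\qquad s=x_2-\alpha x_1-\theta,\qquad \Omega=\{x\in\mathbb R^2:\ s\in\mathbb S\},$$
where $\mathbb S=(0,\infty)$ for a half-plane and $\mathbb S=\mathbb R$ for a junction. The coefficients are a symmetric matrix $a(x,s)$ and scalars $\rho(x,s)$, $V(x,s)$, $\kappa(x)$. We make three assumptions.

- **(H1)** They are bounded, measurable and $\mathbb Z^2$-periodic in $x$. They extend to bounded holomorphic functions of $x_2$ in a fixed strip around $\mathbb R$.
- **(H2)** For real $x$ they are real, and $a,\rho$ are bounded below by a positive constant.
- **(H3)** For some $s_0>0$, the coefficients $a,\rho,V$ do not depend on $s$ for $s\ge s_0$. For a junction, the same holds for $s\le -s_0$.

### 2.2 Mathematical formulation

Let $H_{\alpha,\theta}$ be the self-adjoint operator in $L^2(\Omega,\rho\,dx)$ defined by the form
$$\int_\Omega \big(a\nabla u\cdot\nabla\bar u+V|u|^2\big)\,dx+\int_{s=0}\kappa|u|^2\,dx_1$$
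on $H^1(\Omega)$, or on $H^1_0(\Omega)$ for a Dirichlet cut.

Assumption (H3) defines a periodic operator $H_+$ on $\mathbb R^2$, and a second one $H_-$ for a junction. Let $I$ be a bounded open interval disjoint from their spectra. Let $N_\pm$ be the number of Floquet eigenvalues of $H_\pm$ below $I$. We put $N=N_+$ for a half-plane and $N=N_+-N_-$ for a junction.

Let $(\lambda_j,u_j)$ be an orthonormal basis of eigenpairs of the pure point subspace. The number of bound states per unit length with energy in $B\subset I$ is
$$\nu_{\rm pp}(B)=\lim_{L\to\infty}\frac1{2L}\sum_{\lambda_j\in B}\int_{|x_1|<L}|u_j|^2\rho\,dx .$$
For irrational $\alpha$, the ergodic theorem shows that this limit exists and is constant for almost every $\theta$.

### 2.3 Main results

**Theorem 2.1 (Spectral type).** *For almost every $\alpha$ there is a Lebesgue null set $\mathcal N_\alpha\subset I$ such that, for almost every $\theta$:*

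- *$H_{\alpha,\theta}$ has no singular continuous spectrum in $I\setminus\mathcal N_\alpha$;*
- *each eigenspace with eigenvalue in $I\setminus\mathcal N_\alpha$ has a basis of functions satisfying $\int e^{|x|^\sigma}|u|^2dx<\infty$, for some $\sigma>0$.*

**Theorem 2.2 (Odd $N$, any termination).** *Suppose that $N$ is odd. For almost every $(\alpha,\theta)$, the eigenvalues of $H_{\alpha,\theta}$ in $I\setminus\mathcal N_\alpha$ are dense in $I$. More precisely, for each compact $I_0\subset I$ there is $c>0$ such that*
$$\nu_{\rm pp}(B)\ge c\,|B|\qquad\text{for every Borel set }B\subset I_0. \tag{2.1}$$

To define generic terminations, fix a bounded open interval $\mathbb S_0\subset\mathbb S$. Let $(W_j)$ enumerate the functions
$$\cos(2\pi l\cdot x)\,1_K(s),\qquad \sin(2\pi l\cdot x)\,1_K(s),$$
where $l\in\mathbb Z^2$ and $K\subset\mathbb S_0$ is an interval with rational endpoints. Choose any $c_j>0$ with $\sum c_j\sup|W_j|<\infty$, the supremum being taken over the strip of (H1). Set $W_\omega=\sum\omega_jc_jW_j$, where the $\omega_j$ are independent and uniform in $[-1,1]$. Thus $W_\omega$ is periodic in $x$, and it can be arbitrarily weak and confined to an arbitrarily thin layer.

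**Theorem 2.3 (Any gap, generic termination).** *Suppose that $N\ne0$, and replace $V$ by $V+W_\omega$. For almost every $(\omega,\alpha,\theta)$, there is no absolutely continuous spectrum in $I$. The spectrum in $I\setminus\mathcal N_\alpha$ is pure point, its eigenvalues are dense in $I$, and (2.1) holds.*

For a half-plane, $N\neq0$ in every gap between two bands. This hypothesis cannot be removed, since the junction of a medium with itself has no edge spectrum.

**Remark 2.4.** We do not decide whether $\mathcal N_\alpha$ carries spectrum, nor whether Theorem 2.2 holds for even $N\neq0$. Assumption (H1) allows any contrast, but it excludes obstacles such as those of [8].

The proofs use two commuting conserved quantities: the velocity $Q_1$ along the edge and the rate $Q_2$ at which the energy changes with the offset. The set where $Q_1\ne0$ turns out to be absolutely continuous, and the rest pure point. The total flow associated with $Q_2$ is $N$. Time reversal pairs right-moving and left-moving waves, so these carry an even part of it.

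## 3 Reduction to a lattice operator

### 3.1 Covariant operators

Cut the $y$-axis into unit intervals, so that $L^2(\Omega,dx)=\ell^2(\mathbb Z;\mathfrak h)$ with $\mathfrak h=L^2((0,1)\times\mathbb S)$. For a large constant $c_1$, define
$$h(\theta)=-\rho^{1/2}(H_{\alpha,\theta}+c_1)^{-1}\rho^{-1/2},\qquad E=-(\lambda+c_1)^{-1}.$$
It suffices to study the bounded self-adjoint operator $h$ on a compact interval $J$ in the image of $I$. We fix a slightly larger such interval $J'$, and we keep $\alpha$ in a compact interval containing $0$.

Let $\mathcal M$ be the von Neumann algebra of bounded measurable families $b(\theta)$ whose blocks satisfy
$$b(\theta+\alpha;n,n')=b(\theta;n+1,n'+1).$$
It contains $h$. It has the trace $\tau(b)=\int_{\mathbb T}\operatorname{tr}b(\theta;0,0)\,d\theta$ and the norms $\|b\|_p=\tau(|b|^p)^{1/p}$. The trace is invariant under the action
$$(\gamma_wb)(\theta;n,n')=e^{2\pi iw_1(n-n')}\,b(\theta+w_2;n,n'),\qquad w\in\mathbb R^2,$$
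whose generators are denoted by $\delta=(\delta_1,\delta_2)$.

We call $b$ a *polynomial* if $w\mapsto\gamma_wb$ is a trigonometric polynomial. We call it *analytic* if this map has a bounded holomorphic extension to a tube $|\operatorname{Im}w|<c$. The blocks of an analytic element decay exponentially in $|n-n'|$. For small $\xi\in\mathbb R^2$ we write $b^\xi=\gamma_{i\xi}b$.

### 3.2 A finite number of channels

**Lemma 3.1.** *The element $h$ is analytic. There is a real orthogonal projection $P_0$ of finite rank $m$ in $\mathfrak h$ such that $P=\bigoplus_{n}P_0$ satisfies*
$$\|(h-E)u\|+\|Pu\|\ge c\|u\|,\qquad E\in J'. \tag{3.1}$$
*For $z$ near $J'$, the elements*
$$Z_z=(h-z-iP)^{-1},\qquad A_z=P+iPZ_zP$$
*are analytic, uniformly in $\alpha$ and $z$. On each square of side $c/L$ in the variables $(\alpha,\theta)$, the compression of $A_E$ to $|n|\le L$ is within $Ce^{-cL}$ of a matrix polynomial of degree at most $2L$.*

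The proof is in Appendix A. Put $\Pi=1_{J'}(h)$. By (3.1), $P$ is bounded below on the spectral subspace of any short subinterval of $J'$. Hence $\tau(\Pi)<\infty$, and
$$\text{the vectors }f(h)\Pi Pu\text{ span a dense subspace of }\operatorname{ran}\Pi. \tag{3.2}$$

We write $Z=Z_E$ and $A=A_E$, and regard $A$ as an operator on $\ell^2(\mathbb Z;\mathbb C^m)$. The resolvent identity gives
$$A_z^{-1}=P-iP(h-z)^{-1}P,\qquad \operatorname{Re}A=A^*A=AA^*. \tag{3.3}$$
The first formula holds whenever $h-z$ is invertible, and also with $h^\xi$ and $A^\xi_z$. Moreover, for $v=Pv$,
$$u=-iZv\quad\Longrightarrow\quad (h-E)u=-iAv,\qquad Pu=v-Av. \tag{3.4}$$

Let $s_L(\theta)$ be the smallest singular value of the compression $A_L(\theta)$ of $A(\theta)$ to $|n|\le L$.

**Lemma 3.2.** *For each $\alpha$ and almost every $E\in J$, the number $M(\alpha,E)=\tau(|A|^{-1/2})$ is finite. When it is finite,*
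$$|\{\theta:s_L(\theta)\le\beta\}|\le(2L+1)M\beta^{1/4},\qquad \int_{\mathbb T}\log\det(AA^*)_L\,d\theta\ge-CL.$$

*Proof.* For $\beta<1/2$, (3.4) shows that $1_{|h-E|\le2\beta}Z$ is injective on the range of $1_{|A|\le\beta}$. Thus $\tau(1_{|A|\le\beta})\le\tau(1_{|h-E|\le2\beta})$, which is $O(\beta)$ for almost every $E$.

By (3.3), $s_L$ is at least the lowest eigenvalue of $(AA^*)_L$. For convex $f$, Jensen's inequality gives $\int\operatorname{tr}f((AA^*)_L)\,d\theta\le(2L+1)\tau(f(AA^*))$. Take $f(x)=x^{-1/4}$ and $f(x)=-\log x$. ∎

We shall use two known facts about the finite algebra $P\mathcal MP$.

- **(F1)** If $b$ is analytic and invertible, then $w_j(b)=(2\pi i)^{-1}\tau(b^{-1}\delta_jb)$ is an integer for $j=1,2$. This is the index theorem for noncommutative winding numbers [23], applied to either generator of the rotation algebra.
- **(F2)** If $z\mapsto b(z)$ is holomorphic, then $\tau(\log|b(z)|)$ is subharmonic [7].

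## 4 Velocities and complex deformations

In this section $\alpha$ is any irrational number. A *denominator* is a denominator of one of its continued fraction convergents.

### 4.1 Zooming in on one energy

For $b\in\mathcal M$, let $\tau_E(b)$ be the Lebesgue density at $E$ of the measure $B\mapsto\tau(b1_B(h))$. Take a smooth cutoff $\chi$, supported in $J'$ and equal to $1$ near $J$. For large $T$, put
$$Y=T(h-E),\qquad R=(Y-i)^{-1},\qquad r=\chi(h)R.$$
Then $\|R-r\|=O(1/T)$. For a family $b_T$, write
$$\|b_T\|_\star=\limsup_{T\to\infty}T^{1/2}\|b_T\|_2 .$$

By the Lebesgue differentiation theorem, for almost every $E$,
$$T\,\tau\big(b\,\chi(h)^2F(Y)\big)\longrightarrow\tau_E(b)\int_{\mathbb R}F \tag{4.1}$$
for all continuous $F(x)=O((1+x^2)^{-1})$. In particular $\|br\|_\star^2=\pi\tau_E(b^*b)$. We use (4.1) only for countably many $b$, their linear combinations and their norm limits, so one null set of energies is enough.

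We will also approximate elements $b\in\mathcal M$ by their Fejér means $b_k$ for the action $\gamma$. These are polynomials, they inherit scalar upper and lower bounds from $b$, and they converge strongly to $b$. Hence $\|(b_k-b)c\,\Pi\|_2\to0$ for each $c\in\mathcal M$. Along a subsequence,
$$\|(b_k-b)c\,r\|_\star\to0\qquad\text{for almost every }E. \tag{4.2}$$

The next lemma converts trace estimates into norm estimates.

**Lemma 4.1.** *Let $q$ be a denominator, $K\ge1$ and $b\in\mathcal M$. There is $b'\in\mathcal M$ with*
$$\|b'\|\le CK\sqrt q\,\|b\|_2,\qquad \|b-b'\|\le\frac{C\|\delta b\|}{Kq},\qquad\|b-b'\|_2\le\frac{C\|\delta b\|_2}{Kq}.$$
*Consequently, given $C_0,\epsilon>0$, there is $\beta>0$ with the following property. If $T$ runs through the denominators, $\|\delta b_T\|\le C_0T$ for large $T$, and $\|b_T\|_\star\le\beta$, then $\limsup\|b_T\|\le\epsilon$.*

*Proof.* Let $\varphi$ be a Schwartz function on $\mathbb R^2$ with integral $1$ and Fourier support in $[-1,1]^2$. Put $b'=\int\gamma_{w/Kq}(b)\varphi(w)\,dw$. The last two bounds follow at once.

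The operator $b'$ has band width at most $Kq$. So $\|b'\|^2$ is at most a constant times the supremum of the sums $\sum F(\theta+n\alpha)$ over $\lceil Kq\rceil$ consecutive integers $n$. Here $F(\theta)$ is the squared Hilbert–Schmidt norm of row $0$ of $b'(\theta)$. This row is a trigonometric polynomial of degree at most $Kq$.

Any $q$ consecutive points $\theta+n\alpha$ are $1/(2q)$-separated. The large sieve inequality [21], applied coordinatewise, bounds their contribution by $CKq\int F\le CKq\|b\|_2^2$. There are $O(K)$ such groups of points, which proves the first bound. For the consequence, choose $K$ large and then $\beta$ small. ∎

### 4.2 The two velocities

Let $B_j^t=t^{-1}\int_0^te^{-ish}(\delta_jh)e^{ish}ds$. By the mean ergodic theorem, $B_j^t\Pi$ converges in $\|\cdot\|_2$ as $t\to\infty$. Its limit $Q_j$ is self-adjoint, commutes with $h$, and satisfies $\|Q_j\|\le\|\delta_jh\|$. Let $\Pi_0\le\Pi$ be the projection onto the common kernel of $Q_1$ and $Q_2$ in $\operatorname{ran}\Pi$.

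**Proposition 4.2.** *The operators $Q_1$ and $Q_2$ commute. For almost every $E\in J$,*
$$T\|r(\delta_jh-Q_j)r\|_1\to0,\qquad \|r(\delta_jh-Q_j)r\|_\star=0, \tag{4.3}$$
*and $\tau_E(\Pi_0)=0$.*

*Proof.* **Step 1: commutation.** We have $e^{-ith}\delta_je^{ith}=itB_j^t$. Since $\delta_1\delta_2=\delta_2\delta_1$,
$$[B_1^t,B_2^t]=\frac it\,(\delta_1B_2^t-\delta_2B_1^t).$$
Pair this identity with trace-class polynomials and integrate by parts. The bounded left side then tends weakly to $0$. Its compression by $\Pi$ tends to $[Q_1,Q_2]$.

**Step 2: proof of (4.3).** For fixed $t$, $\delta_jh-B_j^t=[h,c]$ with $c$ bounded. Since $\|Yr\|_2=O(1)$, we get $\|r[h,c]r\|_1=O(T^{-3/2})$. Also
$$\limsup T\|r(B^t_j\Pi-Q_j)r\|_1\le C\,\tau_E(|B_j^t\Pi-Q_j|^2)^{1/2}.$$
The right side tends to $0$ along a sequence of times, for almost every $E$. The second statement follows from $\|b\|_2^2\le\|b\|\|b\|_1$.

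**Step 3: the common kernel.** Write $\chi=\chi\tilde\chi$, with $\tilde\chi$ another cutoff supported in the gap. This shows that $\|\delta_j\chi(h)\|_2<\infty$. Since $\delta_jR=-TR(\delta_jh)R$, (4.3) gives
$$\|T^{-1}\delta_jr+Q_jr^2\|_\star=0.$$
Given $\beta>0$, use (4.2) to find a Fejér mean $p$ of $\Pi_0$ with $\|(p-\Pi_0)r\|_\star\le\beta$ and $\|pQ_jr\|_\star\le\beta$. Then $b=pr$ satisfies $\|T^{-1}\delta_jb\|_\star\le\beta$.

Take $T=\Lambda q$, with $\Lambda\geq1$ fixed, and apply Lemma 4.1 with $K=1$. We obtain $\|b'\|\le C\Lambda^{-1/2}$ and $\|\Pi_0r-b'\|_\star\le C\Lambda\beta$. Pairing with $T\Pi_0r^*|r|^2$ and using (4.1) gives
$$\tau_E(\Pi_0)\le C(\Lambda^{-1/2}+\Lambda\beta).$$
Let $\beta\to0$ and then $\Lambda\to\infty$. ∎

For $\zeta\in\mathbb R^2$, put $Q_\zeta=\zeta_1Q_1+\zeta_2Q_2$ and $\Theta_\zeta=1_{(0,\infty)}(Q_\zeta)$. By commutation, the kernel of $Q_{(t,1)}$ in $\operatorname{ran}\Pi$ is $\operatorname{ran}\Pi_0$ for all but countably many $t$. Fix a countable dense set $\mathcal T=-\mathcal T$ of such values. The vectors $\pm(t,1)$ with $t\in\mathcal T$ are called *admissible*. For them,
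$$\Theta_\zeta+\Theta_{-\zeta}=\Pi-\Pi_0. \tag{4.4}$$

From now on, $T$ runs through the denominators.

### 4.3 Invertibility after deformation

**Proposition 4.3.** *For almost every $E\in J$ and every admissible $\zeta$, the operator $X=T(h^{\zeta/T}-E)$ is invertible for large $T$, and $\|X^{-1}\|=O(1)$.*

*Proof.* Write $D=\zeta\cdot\delta h$ and $Q=Q_\zeta$, so that $X=Y+iD+O(1/T)$. The adjoint $X^*$ corresponds to $-\zeta$, so a lower bound for $X$ is enough. Let $\|\psi\|=1$ and $\|X\psi\|\le1$. Then $\psi=R\psi'$ with $\|\psi'\|\le C_0$.

For $a>0$, let $\sigma,w,p$ be Fejér means of
$$\operatorname{sgn}Q,\qquad\max(|Q|,a),\qquad(1-|Q|/a)_+ .$$
Thus $\|\sigma\|\le1$ and $w\ge a$. We have
$$\operatorname{Im}\langle\sigma\psi,X\psi\rangle=\langle\psi',B\psi'\rangle+o(1),\qquad B=\operatorname{Im}(r^*\sigma YR)+\operatorname{Re}(r^*\sigma Dr).$$

If $\sigma$ is replaced by $\operatorname{sgn}Q$, the first term of $B$ vanishes. By (4.3), the second becomes $r^*|Q|r$, up to a term with $\|\cdot\|_\star=0$. So by (4.2), $\|B-r^*(w-ap)r\|_\star$ is as small as we wish for suitable Fejér means.

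Next, $\tau_E(\Pi1_{|Q|<a})\to\tau_E(\Pi_0)=0$ as $a\to0$. Hence $\|r^*pr\|_\star$ is as small as we wish for small $a$ and suitable Fejér means.

Both operators have derivatives bounded by $CT$ for large $T$, with $C$ independent of $a\le1$ and of the Fejér means. By Lemma 4.1 we can choose first $a$, and then the Fejér means, so that for large $T$
$$\|r^*pr\|\le\frac1{4C_0^2},\qquad\|B-r^*(w-ap)r\|\le\frac a{4C_0^2}.$$
Since $\|r\psi'\|=1+o(1)$, it follows that $\|X\psi\|\ge a/2-o(1)$. ∎

### 4.4 Comparison of the deformed inverses

By (3.3), $A^{\zeta/T}$ is invertible for large $T$. For a polynomial $b\in P\mathcal MP$, define
$$g_\zeta(b)=\tau\big(b^{\zeta/T}(A^{\zeta/T})^{-1}\big).$$

**Proposition 4.4.** *For almost every $E\in J$ and all admissible $\zeta,\zeta'$, the functional $g_\zeta$ is independent of $T$ for large $T$, and*
$$g_\zeta(b)-g_{\zeta'}(b)=-2\pi\,\tau_E\big(b(\Theta_\zeta-\Theta_{\zeta'})\big). \tag{4.5}$$
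*Moreover,*
$$\tau_E(Q_2\Theta_\zeta)\in\mathbb Z,\qquad\tau_E(Q_2)=N. \tag{4.6}$$

*Proof.* **Step 1: a limit formula.** We claim that
$$T\tau\big(b(X^{-1}-R)\big)\longrightarrow-2\pi i\,\tau_E(b\Theta_\zeta). \tag{4.7}$$
Let $Q^a=a(\lfloor Q/a\rfloor+\frac12)$, which takes finitely many values, and let $S=\chi(h)(Y+iQ^a)^{-1}$. Since $|Q-Q^a|\le a/2\le|Q^a|$, (4.1) gives $\|(Q-Q^a)S\|_\star\le C\sqrt a$.

By Proposition 4.3, $X^{-1}$ is a bounded operator times $R$. Also $XS=\chi(h)+(i(D-Q^a)+O(1/T))S$. So (4.3) gives
$$\|S-X^{-1}\chi(h)\|_\star\le C\sqrt a.$$
Now use $X^{-1}-R=-X^{-1}(iD+i+O(1/T))R$, the Cauchy–Schwarz inequality and (4.3). Up to $O(\sqrt a)+o(1)$, the left side of (4.7) equals
$$-iT\tau\big(bS(Q^a+1)r\big)=T\tau\Big(b\chi(h)^2\big[(Y+iQ^a)^{-1}-(Y-i)^{-1}\big]\Big).$$
For real $c\neq0$ we have $\int[(x+ic)^{-1}-(x-i)^{-1}]\,dx=-2\pi i\,1_{c>0}$. Apply (4.1) to each value of $Q^a$, and let $a\to0$. This proves (4.7). It extends to analytic $b\in P\mathcal MP$, because $T\|P(X^{-1}-R)P\|_1$ is bounded.

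By (3.3), the inverses of $A^{\zeta/T}$ and $A_{E\pm i/T}$ are $O(\sqrt T)$ in $\|\cdot\|_2$. So if $b_T$ and $b_T'$ are both $b+O(1/T)$ in $P\mathcal MP$, then
$$\tau\big(b_T(A^{\zeta/T})^{-1}\big)-\tau\big(b_T'A_{E+i/T}^{-1}\big)\longrightarrow-2\pi\tau_E(b\Theta_\zeta). \tag{4.8}$$
By (4.1), the same holds with $A_{E-i/T}$ and $\Pi$ in place of $A^{\zeta/T}$ and $\Theta_\zeta$.

**Step 2: winding numbers.** We have $\delta_jA=-iPZ(\delta_jh)ZP$, together with
$$ZP=i-iZ(h-E),\qquad PZ=i-i(h-E)Z.$$
Since $\|(h-E)r\|_2=O(1/T)$, it follows that
$$\tau_E(\delta_jA\,\Theta_\zeta)=i\tau_E(\delta_jh\,\Theta_\zeta)=i\tau_E(Q_j\Theta_\zeta).$$
So (4.8) gives
$$w_j(A_{E+i/T})-w_j(A^{\zeta/T})\to\tau_E(Q_j\Theta_\zeta),\qquad w_2(A_{E+i/T})-w_2(A_{E-i/T})\to\tau_E(Q_2).$$
By (F1), the limits are integers. By homotopy, $w_j(A_{E\pm i/T})$ does not depend on $T$. Hence $w_j(A^{\zeta/T})$ is eventually constant. The last difference is computed in Appendix B and equals $N$. This proves (4.6).

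**Step 3: independence of $T$.** Take two large denominators $T,T'$ and a small $\lambda\in\mathbb C$. By (F2) and the invariance of $\tau$, the function
$$f_\lambda(x)=\tau\big(\log|(A+\lambda b)^{x\zeta}|\big)$$
is convex in $x$. At $x=1/T$ and at $x=1/T'$ the operator is invertible, and $f_\lambda'=-2\pi(\zeta_1w_1+\zeta_2w_2)$.

By Step 2 and homotopy invariance, these two slopes are equal and independent of $\lambda$. So $f_\lambda$ is affine between the two points, and $f_\lambda(1/T)-f_\lambda(1/T')$ is independent of $\lambda$. Differentiating at $\lambda=0$ in the real and imaginary directions shows that $g_\zeta(b)$ is the same at $T$ and $T'$. The limit (4.8) now yields the exact identity (4.5). ∎

## 5 Localized edge states (proof of Theorems 2.1 and 2.2)

### 5.1 Separating the propagating waves

Let $\mathcal N\subset J$ be a Borel null set that carries the singular part of $B\mapsto\tau(1_B(h))$. We include in it all the null sets of energies discarded in the paper. Then $\Pi_01_{J\setminus\mathcal N}(h)=0$.

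Let $P_n$ be the copy of $P_0$ at site $n$, and put
$$\mu^\theta(dE)=\sum_n2^{-|n|}\operatorname{tr}P_n1_{dE}(h(\theta))P_n .$$
On $\mathbb T\times(J\setminus\mathcal N)$, disintegrate $d\theta\,\mu^\theta(dE)=\mu_E(d\theta)\,dE$.

Fix $t>t'$ in $\mathcal T$, and put
$$\zeta=(t,1),\qquad\zeta'=(t',1),\qquad\Sigma=\Theta_\zeta+\Theta_{\zeta'}-\Pi,\qquad\Sigma'=\Theta_\zeta-\Theta_{\zeta'}.$$
Then $\Sigma^2$ and $\Sigma'^2$ are orthogonal projections with sum $\Pi$. Define the matrix $k$ by
$$P_n\Sigma(\theta)1_{dE}(h(\theta))P_{n'}=k(\theta,E;n,n')\,\mu^\theta(dE),$$
and define $k'$ in the same way from $\Sigma'$. By Cauchy–Schwarz and covariance, $\int|k(\theta,E;n,n')|\,\mu_E(d\theta)\le\tau_E(P)$. In particular, each column of $k$ is $O(1+n^2)$ for $\mu_E$-almost every $\theta$.

Fix $E\in J\setminus\mathcal N$ and one large denominator $T$, and put $\eta=1/T$. If $A^\xi$ is invertible, the matrix
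$$G_\xi(z;n,n')=e^{2\pi\xi_1(n-n')}(A^\xi)^{-1}(\theta;n,n'),\qquad z=\theta+i\xi_2,$$
is the bounded inverse of $A(z)$ on the space $\{v:(e^{-2\pi\xi_1n}v(n))\in\ell^2\}$. On the boundary of the strip $|\operatorname{Im}z|\le\eta$, set
$$(G^>,G^<)=\begin{cases}(G_{\eta\zeta},\,G_{\eta\zeta'})&\text{if }\operatorname{Im}z=\eta,\\ (G_{-\eta\zeta'},\,G_{-\eta\zeta})&\text{if }\operatorname{Im}z=-\eta.\end{cases}$$
We write $\oint$ for the integral over a period of the upper line minus the integral over a period of the lower line. We take $T$ so large that the decay of $A$ and $Z$ dominates all the weights.

**Lemma 5.1.** *The entries of $\Gamma=G^>-G^<$ extend holomorphically to the strip, and $\Gamma(\theta)\,d\theta=-2\pi k'\mu_E(d\theta)$. For $f$ periodic, holomorphic in the strip and continuous up to its boundary,*
$$\oint fG^>dz=\oint fG^<dz=-2\pi\int fk\,d\mu_E. \tag{5.1}$$
*Let $\Lambda(z)$ be the matrix whose row $j$ is $\Gamma_j1_{[j,\infty)}A$, where $\Gamma_j$ is row $j$ of $\Gamma$. It is covariant, holomorphic in the strip, and decays exponentially off the diagonal. It satisfies*
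$$\Lambda\Gamma=-\Gamma,\qquad Ak=0,\qquad\Lambda k=0, \tag{5.2}$$
*the last two identities holding $\mu_E$-almost everywhere.*

*Proof.* The Laurent coefficients $\int e^{-2\pi ilz}G_{\eta\zeta}(z;n,n')\,dz$ are the values of $g_\zeta$ on monomials. By (4.4) and (4.5),
$$g_\zeta-g_{\zeta'}=g_{-\zeta'}-g_{-\zeta}=-2\pi\tau_E(\,\cdot\,\Sigma'),\qquad g_\zeta-g_{-\zeta'}=g_{\zeta'}-g_{-\zeta}=-2\pi\tau_E(\,\cdot\,\Sigma). \tag{5.3}$$
So $\Gamma$ has the same Laurent coefficients on the two lines. Its Fejér sums converge uniformly on both lines, hence in the strip. The formula for $\Gamma$ and (5.1) follow from (5.3).

We have $A\Gamma=\Gamma A=0$. So row $j$ of $\Lambda$ also equals $-\Gamma_j1_{(-\infty,j)}A$. The two expressions show that $\Lambda$ decays at the rate of $A$.

On the boundary, let $\widetilde G$ be the matrix with rows $\widetilde G_j=G_j^>1_{[j,\infty)}+G_j^<1_{(-\infty,j)}$. These rows are bounded functionals on both weighted spaces, and
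$$\widetilde GA=1+\Lambda. \tag{5.4}$$
Hence $\Lambda G^>=\widetilde G-G^>$ and $\Lambda G^<=\widetilde G-G^<$, which gives $\Lambda\Gamma=-\Gamma$. Row $j$ of $\Lambda G^>$ is $-\Gamma_j1_{(-\infty,j)}$, which is holomorphic. So is $AG^>=1$. By (5.1) and Cauchy's theorem, all Fourier coefficients of the measures $\Lambda k\,\mu_E$ and $Ak\,\mu_E$ vanish. ∎

The condition $\Lambda v=0$ expresses that a solution $v$ has no propagating component. We now show that such solutions decay.

### 5.2 Barriers along the edge

**Lemma 5.2.** *There is a constant $C_1=C_1(\alpha,E)$ with the following property. Let $t\ge2C_1$ and $t'=-t$. Then there is $c>0$ and, for every large $L$, an interval $I_L\subset\mathbb T$ of length at least $c/L$, such that*
$$\sum_{|j|\le L/2}|v(j)|^2\le e^{-cL}\sum_ne^{-2|n|/L}|v(n)|^2$$
*whenever $\theta\in I_L$, $v$ is polynomially bounded and $A(\theta)v=\Lambda(\theta)v=0$.*

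*Proof.* Put $\varepsilon=t\eta$, so that $|\widetilde G(z;j,n)|\le Ce^{-2\pi\varepsilon|j-n|}$. Give row vectors the Hilbert norm $(\sum e^{2|n|/L}|\phi(n)|^2)^{1/2}$. Let $U(z)$ be the exterior product of the $m(2L+1)$ scalar rows of $A(z)$ with $|n|\le L$.

The function $u(x)=\int\log\|U(\theta+ix)\|\,d\theta$ is convex. It is at most $CL$ on a fixed neighbourhood of $0$, and $u(0)\ge-CL$ by Lemma 3.2. Therefore
$$u(\pm\eta)\le u(0)+C_1\eta L, \tag{5.5}$$
where $C_1$ does not depend on $t$, $T$ or $L$.

Let $\phi$ range over the scalar rows of $1+\Lambda(z)$ with $|j|\le L/2$, and put
$$d(z)^2=\sum_\phi\|\phi\wedge U\|^2/\|U\|^2.$$
This is the sum of the squared distances from the rows $\phi$ to the span of the rows defining $U$. Truncating $\widetilde G_j$ to $|n|\le L$ in (5.4) gives $d^2\le CLe^{-2\pi\varepsilon L}$ on the boundary of the strip.

The function $\log\big(\sum_\phi\|\phi\wedge U\|^2+e^{-2\pi\varepsilon L}\|U\|^2\big)$ is subharmonic. Compare its mean on the real line with its means on the two boundary lines, and use (5.5). We get
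$$\int_{\mathbb T}\log\big(1+e^{2\pi\varepsilon L}d(\theta)^2\big)\,d\theta\le2C_1\eta L+O(\log L).$$
Since $\varepsilon\ge2C_1\eta$, it follows that $d^2\le e^{-\pi\varepsilon L}$ on a set of measure at least $1/2$.

For $\beta=1,2$, consider
$$F_\beta(\theta)=\sum_\phi\|\phi\wedge U\|^2-\beta e^{-\pi\varepsilon L}\|U\|^2.$$
Both functions extend holomorphically to the strip and are bounded there by $e^{CL}$. Since $u(0)\ge-CL$, one of them has modulus at least $e^{-CL}$ at some real point. By Jensen's formula, that function has $O(L)$ real zeros. It is nonpositive on a set of measure at least $1/2$, so it is negative on an interval $I_L$ of length at least $c/L$.

On $I_L$ we have $d^2\le2e^{-\pi\varepsilon L}$. The rows of $A$ annihilate $v$, and $(1+\Lambda)v=v$. The estimate follows by Cauchy–Schwarz. ∎

### 5.3 Decay

Call $\theta$ *$L$-resonant* if $s_L(\theta)\le\exp(-L^{1/3})$. The next lemma is proved in Appendix C.

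**Lemma 5.3.** *There is $\nu>1$ such that, for almost every $(\alpha,E)$ and all large $L$, there is no pair of $L$-resonant points $\theta$ and $\theta+n\alpha$ with $L^\nu\le|n|\le L^{2\nu}$.*

**Proposition 5.4.** *For almost every $(\alpha,E)$, the following holds in the setting of Lemma 5.2. For every $\theta$, any solution of $A(\theta)v=\Lambda(\theta)v=0$ with $v(n)=O(1+n^2)$ satisfies*
$$|v(n)|\le C\exp(-c|n|^{1/(4\nu)}).$$

*Proof.* For almost every $\alpha$, the denominators eventually satisfy $q_{k+1}\le q_k^{3/2}$. So for large $\ell$, any $\ell^2$ consecutive points of an orbit meet $I_\ell$.

Let $v\ne0$, $L=2\ell^2$ and $|n|\le L^{2\nu}$. Choose $n_-\in[n-L,n-\ell^2]$ and $n_+\in[n+\ell^2,n+L]$ with $\theta+n_\pm\alpha\in I_\ell$. By Lemma 5.2 and covariance, $|v|\le e^{-c\ell}$ within distance $\ell/2$ of $n_\pm$. Since $A$ decays exponentially, $v'=1_{[n_-,n_+]}v$ satisfies $\|Av'\|\le e^{-c'\ell}$. Hence
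$$s_L(\theta+n\alpha)\,\|v'\|\le e^{-c'\ell}.$$

For $n=0$, the norm $\|v'\|$ stays bounded below as $\ell\to\infty$. So $\theta$ is $L$-resonant. By Lemma 5.3, $\theta+n\alpha$ is not $L$-resonant for $L^\nu\le|n|\le L^{2\nu}$. For those $n$ we get $|v(n)|\le\exp(L^{1/3}-c'\ell)$. These ranges cover all large $|n|$. ∎

### 5.4 Proof of Theorem 2.1

Take $t\in\mathcal T$ with $t>0$, and $t'=-t$. By Lemma 5.1, the measures $k'\mu_E(d\theta)\,dE$ are absolutely continuous with respect to $d\theta\,dE$. So for almost every $\theta$, the measures $P_n\Sigma'1_{dE}(h)P_{n'}$ are absolutely continuous on $J\setminus\mathcal N$. By (3.2),
$$\operatorname{ran}\Sigma'^2\,1_{J\setminus\mathcal N}(h)\ \text{ lies in the absolutely continuous subspace.}$$

Let $J_t=\{E\in J\setminus\mathcal N:2C_1(\alpha,E)\le t\}$. Apply (5.2), Proposition 5.4 and Fubini's theorem. For almost every $\theta$ and $\mu^\theta$-almost every $E\in J_t$, all columns $v$ of $k$ decay as in Proposition 5.4. By (3.4), each nonzero column gives an eigenfunction $u=-iZv$ with the same type of decay in $y$.

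Thus the measures $P_n\Sigma1_{dE}(h)P_{n'}$ on $J_t$ are carried by eigenvalues. By (3.2), $\operatorname{ran}\Sigma^21_{J_t}(h)$ lies in the pure point subspace. Since $\Sigma^2+\Sigma'^2=\Pi$, there is no singular continuous spectrum in $J_t$, and the pure point projection satisfies
$$\Pi_{\rm pp}1_{J_t}(h)=\Sigma^21_{J_t}(h). \tag{5.6}$$
The sets $J_t$ exhaust $J\setminus\mathcal N$.

At an eigenvalue $E\in J_t$, the functions $u$ above are multiples of the columns of $\Sigma1_{\{E\}}(h)P$. By (3.2) and (5.6), they span a dense subspace of the eigenspace. They also decay exponentially in $s$, by the Combes–Thomas estimate for $H_\pm$. The Cauchy–Schwarz inequality combines the two decay estimates into the stated one. ∎

### 5.5 Proof of Theorem 2.2

Complex conjugation fixes $h$ and $Q_2$, and it changes the sign of $Q_1$. So it exchanges $\Theta_\zeta$ and $\Theta_{\zeta'}$, where $\zeta=(t,1)$ and $\zeta'=(-t,1)$. By (4.6),
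$$\tau_E(Q_2\Sigma)=2\tau_E(Q_2\Theta_\zeta)-N\equiv N\pmod 2.$$
If $N$ is odd, (5.6) gives, for almost every $E\in J_t$,
$$1\le|\tau_E(Q_2\Sigma)|\le\|\delta_2h\|\,\tau_E(\Pi_{\rm pp}).$$
By the ergodic theorem, $\nu_{\rm pp}$ is the measure $B\mapsto\tau(\Pi_{\rm pp}1_B(h))$, written in the variable $\lambda$. This proves (2.1). Applying it to $B\setminus\mathcal N_\alpha$, for every interval $B$ with rational endpoints, gives the density of the eigenvalues. ∎

## 6 Generic terminations (proof of Theorem 2.3)

The projection $P$ and the constants of Lemma 3.1 can be chosen uniformly in $\omega$. We return to an arbitrary pair $t>t'$ in $\mathcal T$. By (5.3), the functional
$$\Psi=g_\zeta-g_{\zeta'}+g_{-\zeta}-g_{-\zeta'}$$
vanishes at almost every energy. If the four vectors $\pm\eta\zeta$, $\pm\eta\zeta'$ are held fixed, $\Psi$ remains defined for nearby $\omega$ and is analytic in each $\omega_j$. We show that its vanishing is unstable when both families of waves are present.

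**Lemma 6.1.** *Let $E\in J\setminus\mathcal N$. If $\Gamma\ne0$ and $k\mu_E\ne0$, then $\partial_{\omega_j}\Psi\ne0$ for some $j$.*

*Proof.* Suppose that all these derivatives vanish. For $w\in L^\infty((0,1)\times\mathbb S_0)$, let $w_n$ be its translate to cell $n$. For $p\in\mathbb Z$, the variation of $V$ by $\sum_ne^{2\pi ip(\theta+n\alpha)}w_n$ produces the variation
$$\dot A(z)=\sum_ne^{2\pi ip(z+n\alpha)}b_n(z),\qquad b_n=-iPZh\rho^{-1}w_nhZP.$$
Each inverse $G$ varies by $-G\dot AG$. So the variation of $\Psi$ on a monomial has the form $\sum_ne^{2\pi ipn\alpha}c_n$, where
$$c_n=\oint e^{2\pi ilz}\big(G^>b_nG^>-G^<b_nG^<\big)(z;n_1,n_2)\,dz.$$
The integers $l,n_1,n_2$ can be chosen independently of $p$.

The matrix $b_n$ is exponentially concentrated near $n$. The rows and columns of each $G$ belong to dual weighted $\ell^2$ spaces. Hence each $c_n$ is the integral of $w$ against an $L^1$ function, and the $L^1$ norms are summable in $n$.

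For fixed $p$, the functions $w$ supplied by the $W_j$ span a weak-$*$ dense subspace of $L^\infty$. Therefore $\sum_ne^{2\pi ipn\alpha}c_n=0$ for every $w$ and every $p$. The points $n\alpha$ are distinct in $\mathbb T$, so $c_n=0$ for every $n$.

Now
$$G^>b_nG^>-G^<b_nG^<=G^<b_n\Gamma+\Gamma b_nG^<+\Gamma b_n\Gamma,$$
and the last term is holomorphic. By (5.1), $kb_n\Gamma+\Gamma b_nk=0$ for $\mu_E$-almost every $\theta$. Multiply on the left by $\Lambda$ and use (5.2). We obtain
$$\Gamma b_nk=0. \tag{6.1}$$

Using a countable dense family of functions $w$, we find $\theta$ at which (5.2) and (6.1) hold for all $w$ and $k(\theta)\neq0$. Also $\Gamma(\theta)\ne0$: otherwise $\Gamma$ would vanish on a dense orbit, hence everywhere. Take a nonzero column $v$ of $k(\theta)$, and let $v'$ be the transpose of a nonzero row of $\Gamma(\theta)$.

The operators $Z$ and $A$ equal their transposes. So by (3.4), $u=\rho^{-1/2}Zv$ and $u'=\rho^{-1/2}Zv'$ are nonzero weak solutions of $H_{\alpha,\theta}u=\lambda u$. Equation (6.1) says that $\int w_nuu'=0$ for all $w$. Thus $uu'=0$ in a cell of the layer.

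Both solutions are continuous. A nonzero solution of a planar elliptic equation with real bounded coefficients cannot vanish on an open set [1]. This is a contradiction. ∎

**Step 1: coexistence is exceptional.** The number $\tau(b^\xi(A^\xi)^{-1})$ is locally constant in $\xi$, by Cauchy's theorem. So the four vectors defining $\Psi$ can be replaced by nearby rational vectors.

Fix four rational vectors, a monomial $b$ and an index $j$. Consider the Borel set of $(\alpha,\omega,E)$ where $\Psi$ is defined, $\Psi(b)=0$ and $\partial_{\omega_j}\Psi(b)\ne0$. Its sections in the variable $\omega_j$ are countable, so it is null. There are countably many such sets.

By Lemma 6.1, for almost every $(\alpha,\omega,E)$ and all $t>t'$ in $\mathcal T$, one of the measures $k\mu_E$ and $k'\mu_E$ is zero. By (3.2), this means that almost everywhere
$$\tau_E(\Sigma^2)=0\quad\text{or}\quad\tau_E(\Sigma'^2)=0. \tag{6.2}$$

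**Step 2: only the trapped waves remain.** Consider the distribution of $-Q_2/Q_1\in\mathbb R\cup\{\infty\}$ under $\tau_E$. It has no atom in $\mathcal T$, and it is symmetric by complex conjugation. The projection $\Sigma'^2$ corresponds to the interval $(t',t)$. By (6.2), each such interval has either no mass or all the mass.

By symmetry, an interval with $0<t'<t$ cannot have all the mass. So the distribution is concentrated either at $0$ or at $\infty$. In the first case $\tau_E(Q_2)=0$, which contradicts $\tau_E(Q_2)=N\ne0$. Hence $\Sigma'1_{J\setminus\mathcal N}(h)=0$ for every pair $t>t'$.

By (5.6), the spectrum in $J\setminus\mathcal N$ is pure point. The null set $\mathcal N$ carries no absolutely continuous spectrum. Finally,
$$|N|=|\tau_E(Q_2)|\le\|\delta_2h\|\,\tau_E(\Pi_{\rm pp}),$$
which gives (2.1) and the density of the eigenvalues. ∎

## Appendix A. Proof of Lemma 3.1

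**Analyticity.** In the variables $(y,s)$, the form domain is fixed and the gradient is $(\partial_y-\alpha\partial_s,\partial_s)$. The coefficients are evaluated at $x_2=\alpha y+\theta+s$. Conjugation by $e^{2\pi iw_1y}$ replaces $\partial_y$ by $\partial_y-2\pi iw_1$.

By (H1), a small complex $w$ therefore changes the coercive form of $H_{\alpha,\theta}+c_1$ holomorphically and by a small relative amount. The Lax–Milgram lemma shows that $h$ is analytic. Replacing $y$ by $\lfloor y\rfloor$ in the weight only adds a bounded factor that is entire in $w_1$.

**The estimate (3.1).** Let $\|u\|=1$ and $\|(h-E)u\|\le\beta$. Then $v=E^{-1}\rho^{-1/2}hu$ satisfies
$$\|v\|_{H^1}\le C,\qquad\|\rho^{1/2}v-u\|\le C\beta,\qquad\|(H_{\alpha,\theta}-\lambda)v\|\le C\beta.$$
Multiply $v$ by a cutoff that vanishes for $|s|\le K$ and equals $1$ for $|s|\ge2K$. The commutator is $O(1/K)$ in $H^{-1}$. Since $\lambda$ lies in a gap of the periodic operators, $\|v\|_{L^2(|s|>2K)}\le C(\beta+1/K)$.

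By Rellich's theorem, there is a real projection $P_0$ of finite rank such that, in each cell and uniformly in the parameters,
$$\|(1-P_0)1_{|s|<2K}\,\rho^{1/2}v\|\le K^{-1}\|v\|_{H^1(\text{cell})}.$$
For large $K$ and small $\beta$, we obtain $\|Pu\|\ge1/2$. This proves (3.1).

If $f=(h-E\mp iP)u$, then $\|Pu\|^2\le\|f\|\|u\|$. Together with (3.1), this shows that $h-E-iP$ is uniformly invertible. A Neumann series gives the analyticity of $Z_z$ and $A_z$.

**Dependence on the slope.** Near $\alpha_0$, replace $\alpha y$ in the argument of the coefficients by
$$\alpha_0y+(\alpha-\alpha_0)\,y\,1_{|y|\le2L}.$$
By the same perturbation argument, the resulting operator $\widetilde A$ is bounded and holomorphic for complex $|\alpha-\alpha_0|<c/L$ and $|\operatorname{Im}\theta|<c$.

For real parameters, the two problems agree on $|y|\le2L$, and their inverses remain bounded after conjugation by $e^{\pm cy}$. The resolvent identity gives $\|A_L-\widetilde A_L\|\le Ce^{-cL}$. On a smaller square, it remains to truncate the Taylor series of $\widetilde A_L$.

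For nonreal $z$, the same comparison shows that the blocks of $A_z^{\pm1}$ and $\delta_2A_z$ are continuous in $\alpha$. ∎

## Appendix B. Computation of the spectral flow

We prove that $w_2(A_{E+i/T})-w_2(A_{E-i/T})=N$. Both integers are continuous in $\alpha$ and $E$. So we may take $\alpha=0$ and choose $E\in J$ freely.

At $\alpha=0$, Floquet theory in $y$ identifies $w_2(A_z)$ with the winding number of
$$\theta\mapsto\det\big((h_0(\theta)-z)(h_0(\theta)-z-iP_0)^{-1}\big).$$
Here $h_0(\theta)$ is the operator for the problem on the cylinder $x_1\in\mathbb R/\mathbb Z$. Its spectrum in $J'$ is discrete.

Locally, the determinant is the product of the factors $E_j(\theta)-z$, over the eigenvalues near $E$, with a continuous nonvanishing function. An upward crossing of $E$ changes its argument by $\pi$ for $z=E+i0$ and by $-\pi$ for $z=E-i0$. The difference of the winding numbers is thus the upward spectral flow $\mathrm{Sf}$ over one period in $\theta$.

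We compute $\mathrm{Sf}$ by the counting method of [16]. For a large integer $\ell$, truncate the cylinder by a Dirichlet condition at $x_2=2\ell$, and also at $x_2=-\ell$ for a junction. Let $\theta$ run over $[0,\ell]$.

Eigenfunctions with energy in the gap decay exponentially away from the cut and from the artificial ends. So, up to a uniform error $o(1)$, the eigenvalues near $E$ are those of the cut together with those of the ends. The eigenvalues of the ends do not depend on $\theta$ or $\ell$. Choose $E$ different from them and from the eigenvalues of $h_0(0)$.

Let $n(\theta)$ be the number of eigenvalues of the truncated problem below $E$. For large $\ell$, we then have $n(0)-n(\ell)=\ell\,\mathrm{Sf}$. On the other hand, the integrated density of states of each periodic medium on the cylinder is $N_\pm$ per unit length, whatever the conditions at the ends. Dirichlet–Neumann bracketing gives $n(0)-n(\ell)=N\ell+o(\ell)$. Hence $\mathrm{Sf}=N$. ∎

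## Appendix C. Proof of Lemma 5.3

Fix $E$. Put $\beta=\exp(-L^{1/3})$ and $d=m(2L+1)$, and consider the slopes with $M(\alpha,E)\le L$. Cover the parameter set by $O(L^2)$ squares as in Lemma 3.1. On each square, let $B(\alpha,\theta)$ be the polynomial approximation of $A_L$, and set
$$p=|\det B|^2-4\beta^2\|\operatorname{adj}B\|_{\rm HS}^2.$$
This is a real polynomial of degree $O(L^2)$.

At a resonant point we have $p\le0$. Conversely, $p\le0$ implies $s_L\le3\beta\sqrt d$. By Lemma 3.2, the latter holds on a set of $\theta$ of measure less than $\beta^{1/5}$. So each resonant $\theta$ lies within $\beta^{1/5}$ of a root of the nonzero polynomial $p(\alpha,\cdot)$.

Remove finitely many values of $\alpha$. By Bézout's theorem, the roots in all the squares then form at most $L^{C_2}$ graphs of monotone functions $\theta_i(\alpha)$, each defined on an interval. A double resonance implies
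$$\operatorname{dist}(n\alpha-f(\alpha),\mathbb Z)\le2\beta^{1/5},\qquad f=\theta_i-\theta_j, \tag{C.1}$$
for some pair $i,j$.

The total variation of $f$ is at most $2$. By the Hardy–Littlewood maximal inequality, $f$ is Lipschitz with constant $L^\nu/2$ outside a set of measure $CL^{-\nu}$. On the remaining set, and for $|n|\ge L^\nu$, the map $\alpha\mapsto n\alpha-f(\alpha)$ expands distances by at least $|n|/2$. Its range lies in an interval of length $O(|n|)$. So (C.1) holds there on a set of measure at most $C\beta^{1/5}$.

The slopes with a double resonance at scale $L$ therefore have measure at most
$$CL^{2C_2}\big(L^{-\nu}+L^{2\nu}\beta^{1/5}\big).$$
This is summable in $L$ for $\nu=2C_2+2$. By the Borel–Cantelli lemma, the conclusion holds for almost every $\alpha$ with $M(\alpha,E)<\infty$. Lemma 3.2 and Fubini's theorem finish the proof. ∎
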